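\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\title{Analysis of the local spectral distribution of large dimensional information-plus-noise type matrices with an arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
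\maketitle

\begin{abstract}
We give a criterion under which the limiting density of an information-plus-noise matrix governs its bulk spectrum down to individual eigenvalues. The noise is complex Gaussian with an arbitrary variance profile. The criterion is that the electrical network whose conductances are the second moments of the entries has resistance below a negative power of the logarithm of the dimension. Under it we prove a local law, complete delocalization of the eigenvectors, and convergence of the local eigenvalue statistics to the sine process. No geometry or translation invariance is assumed. For random band matrices of width $W$ on a torus of side $L$, the results hold when $W\ge\sqrt L(\log L)^C$ in dimension one, and when $W\ge(\log L)^C$ in every higher dimension.
\end{abstract}

\section{Introduction}

This paper concerns the fine structure of the spectrum of
\begin{equation}\label{model}
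B_n=(R_n+X_n)(R_n+X_n)^*,
\end{equation}
where $R_n$ is a real nonrandom $n\times N$ matrix and $X_n$ has independent, centered, circularly symmetric complex Gaussian entries with variances $s_{ij}\ge0$. The variances need not follow any pattern, and most of them may vanish.

We first recall what is known. The density and the support of the limiting spectral distribution (LSD) were analyzed by Silverstein and Choi \cite{SC} for sample covariance matrices, and by Dozier and Silverstein \cite{DS} for a signal in white noise. Zhou, Hu, Bai and Silverstein \cite{ZHBS} treated noise with a covariance matrix that commutes with $R_nR_n^*$. When the noise is Gaussian, a rotation turns their model into \eqref{model} with $R_n$ diagonal and $s_{ij}=t_i/N$. Equations for the LSD under a general profile are given in \cite{HLN}.

The LSD counts eigenvalues in intervals of fixed length. One would like to know whether its density remains valid in intervals holding few eigenvalues, and what the eigenvectors and spacings look like there. For noise of mean-field type much is known; see \cite{AEK} for Gram matrices, \cite{HHB} for the right edges of noncentral covariance matrices, and \cite{HK} for sparse random graphs. For a general profile there is an obstruction, Anderson localization. The local law of Erd\H os, Knowles, Yau and Yin \cite{EKYY1} allows general doubly stochastic profiles, but it stops at intervals whose length is the largest variance. The method of \cite{EKYY2} goes further when the random walk defined by the profile mixes quickly.

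The most studied slowly mixing profiles are bands of width $W$ on a torus $\mathbb Z_L^D$. Delocalization and universality were proved for $D=1$ and $W\ge L^{1/2+\epsilon}$ by Yau and Yin \cite{YY} and by Erd\H os and Riabov \cite{ER}. They were proved for $D\ge2$ and $W\ge L^{\epsilon}$ in \cite{DYYY2,DYYY3}. These proofs analyze a hierarchy of products of resolvents and use the geometry of the lattice. For the related problem of absolutely continuous spectrum of the Anderson model in infinite volume, see the recent preprint \cite{OA}.

Our aim is one criterion for all profiles. Going back to Thouless \cite{Th}, physicists expect delocalization whenever the dimensionless resistance of the sample is small. We prove this up to logarithmic factors.

It costs nothing to work with Hermitian $d\times d$ matrices
\[
H=A+X,\qquad \E X_{ab}X_{ce}=S_{ab}\delta_{ae}\delta_{bc},
\]
where $A$ is real symmetric and nonrandom, $X$ is centered Gaussian, and $S$ is symmetric with nonnegative entries. The singular values and vectors of $R_n+X_n$ are obtained from
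\begin{equation}\label{herm}
d=n+N,\qquad A=\begin{pmatrix}0&R_n\\R_n^T&0\end{pmatrix},\qquad S=\begin{pmatrix}0&(s_{ij})\\(s_{ij})^T&0\end{pmatrix}.
\end{equation}
For a vector $v$ we write $\hat v$ for the diagonal matrix with diagonal $v$. Products and quotients of vectors are entrywise. The symbol $\|\cdot\|$ denotes the Euclidean or the operator norm. For a matrix, $\|\cdot\|_\infty$ is the largest absolute row sum and $\|\cdot\|_{\max}$ is the largest absolute entry.

For $z\in\mathbb C^+$, the equation
\begin{equation}\label{dyson}
M=\big(A-z-\widehat{Sm}\big)^{-1},\qquad m=\diag M,
\end{equation}
has a unique solution with $\Im M>0$ \cite{HRS}. For the model of \cite{ZHBS} it reduces to the finite-$n$ form of the pair of equations studied there. Fix $C_0>0$. We call $E\in\mathbb R$ \emph{regular} if the following hold for all $z=E+i\eta$ with $0<\eta\le1$:
\begin{description}
\item[(a)] $\|A\|+\|S\|_\infty+|E|\le C_0$.
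\item[(b)] $(S\Im m)_a\ge1/C_0$ for every $a$.
\item[(c)] $\|M\|_\infty\le C_0$.
\item[(d)] $\sum_a(A_{aa}-E)^2|v_a|^2+\sum_{a,b}S_{ab}|v_a+v_b|^2\ge\|v\|^2/C_0$ for all $v\in\mathbb C^d$.
\end{description}

\begin{remark}
Condition (b) says that $E$ lies in the bulk. It gives $\|M\|\le C_0$, so the row sums of $S$ are bounded below. It also implies (c), with a larger constant, when $A$ is block diagonal with blocks of bounded size; this covers diagonal $R_n$. Condition (d) excludes a hard edge, and for \eqref{herm} it holds whenever $E$ stays away from zero. If $A=0$ and $S$ is doubly stochastic, then $M=m_{\rm sc}(z)I$, and every compact subset of $(-2,2)\setminus\{0\}$ consists of regular energies for some $C_0$.
\end{remark}

Give the edge $\{a,b\}$ the conductance $\E|H_{ab}|^2$. The energy of a potential $h\in\mathbb R^d$ is
\[
\cE(h)=\frac12\sum_{a,b}(S_{ab}+A_{ab}^2)(h_a-h_b)^2,\qquad \cE_\eta(h)=\cE(h)+\eta\|h\|^2 .
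\]
Let $\Pi$ be $S$ with its rows normalized to sum to one. Put $s_*=\|S\|_{\max}$ and $\osc v=\max_av_a-\min_av_a$. With $0/0=0$, define
\begin{equation}\label{res}
r=s_*+\sup_h\frac{(\osc\Pi h)^2}{\cE(h)},\qquad r(\eta)=s_*+\sup_h\frac{\|\Pi h\|_\infty^2}{\cE_\eta(h)} .
\end{equation}
The first supremum is the largest effective resistance between the noise neighborhoods of two indices. The second is the largest resistance from such a neighborhood to the ground, when each index is grounded by a conductance $\eta$. If a regular energy exists, then
\begin{equation}\label{rr}
\frac1{d\eta}\le r(\eta)\le C\Big(r+\frac1{d\eta}\Big).
\end{equation}
The lower bound comes from constant $h$, and the upper bound from $\|\Pi h\|_\infty\le\osc\Pi h+Cd^{-1/2}\|h\|$.

Throughout, $\ell=\log d$ and $d\to\infty$. The data $A,S,E$ may depend on $d$, while the constants $c,C$ do not. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-c\ell^2}$. Let $\lambda_i,u_i$ be the eigenvalues and orthonormal eigenvectors of $H$, and let $G(z)=(H-z)^{-1}$. At a regular energy the limit $m(E)=m(E+i0)$ exists (Lemma \ref{pert}), and the density is $\rho(E)=(\pi d)^{-1}\sum_a\Im m_a(E)$.

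\begin{theorem}\label{main}
Let $E$ be regular.
\begin{description}
\item[(i)] If $z=E+i\eta$, $0<\eta\le1$ and $r(\eta)\le\ell^{-60}$, then w.o.p.
\[
\|G(z)-M(z)\|_{\max}\le C\ell^5\sqrt{r(\eta)} .
\]
\item[(ii)] If $r\le\ell^{-61}$, then w.o.p.\ $\|u_i\|_\infty^2\le C\ell^{61}/d$ for all $i$ such that $\lambda_i$ is regular.
\item[(iii)] Let $q=\ell^{8000}$ and suppose $r\le1/q$. Let $E'$ be independent of $H$ and uniform on the interval of length $q/d$ centered at $E$. Then $\sum_i\delta_{d\rho(E)(\lambda_i-E')}$ converges in distribution to the determinantal sine process of intensity one. If also $\sum_a1/S_{aa}=o(d^2/q^2)$, the same is true with $E'=E$.
\end{description}
\end{theorem}

\begin{corollary}\label{band}
Fix $D\ge1$ and $\kappa>0$. On $\mathbb Z_L^D$ let $A=0$ and $S_{ab}=(2W+1)^{-D}I(\|a-b\|_\infty\le W)$, where $2W+1\le L$. Suppose that
\[
W\ge\sqrt L\,(\log L)^{32}\quad(D=1),\qquad W\ge(\log L)^{32}\quad(D\ge2).
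\]
Then w.o.p.\ all eigenvectors with $|\lambda_i|\le2-\kappa$ satisfy $\|u_i\|_\infty^2\le C(\log L)^{61}L^{-D}$. With $4001$ in place of $32$, Theorem \ref{main}(iii) applies to every $|E|\le2-\kappa$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{band}]
The Fourier multiplier $\widetilde S(p)$ is a product of normalized Dirichlet kernels. Hence $\widetilde S\ge-1/2$, which gives (d), and $1-\widetilde S(p)\ge c\min(1,W^2|p|^2)$. By Parseval's identity,
\[
r\le s_*+\frac4{L^D}\sum_{p\ne0}\frac{\widetilde S(p)^2}{1-\widetilde S(p)}\le\frac C{W^D}+\frac C{L^D}\sum_{0<|p|\le1/W}\frac1{W^2|p|^2}.
\]
This is at most $CL/W^2$ for $D=1$, $C(\log L)/W^2$ for $D=2$, and $CW^{-D}$ for $D\ge3$.
\end{proof}

\begin{remark}
For $D=1$ the eigenvectors are localized on the scale $W^2$ \cite{Dr}, so the condition on $r$ can be improved by logarithmic factors at most. For $D=2$ the corollary gives delocalization on tori of side up to $\exp(W^{1/32})$, whereas \cite{DYYY2} reaches any fixed power of $W$. For Gaussian weights on any deterministic $k$-regular graph whose random walk has spectral gap $\gamma$, one has $r\le C/(k\gamma)$. We have not optimized the exponents. Real or non-Gaussian noise, spectral edges, and signals violating (c) are not treated.
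\end{remark}

The main tool is the conductance matrix $\cD=\frac14(I-(|U_{ab}|^2))$ of a unitary scattering matrix $U$ built from the resolvent, as in the Landauer--B\"uttiker formalism. We switch the noise on as a Brownian motion and move the spectral parameter along a characteristic, following \cite{vSW,DY,YY}. Unitarity makes every error in the evolution of $\cD$ small relative to an energy form, and the variance of the matrix-valued martingale part is controlled by the resistance. This closes the estimates with no hierarchy.

Several other ideas are borrowed. Matrix concentration in the energy norm comes from spectral sparsification \cite{SS,KS}. Resistances control the fluctuations of a supersymmetric model of band matrices in \cite{DSZ}. Lemma \ref{fa} is a weak form of fluctuation averaging \cite{EKYY1}, proved by the Stein-type argument of \cite{Ch}, and the step from $\ell^1$ to $\ell^2$ to pointwise bounds is modeled on Nash's argument for heat kernels. The passage from ergodicity of eigenvectors to universality follows \cite{XYYY} and uses the theorem of \cite{LSY}.

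Parts (i) and (ii) are proved in the next section, and part (iii) in Section \ref{sec3}. Two auxiliary results are left to the appendix.

\section{Existence of a local law}\label{sec2}

Fix a regular $E$, a point $z=E+i\eta$ with $0<\eta\le1$, and a number $\psi>0$ with $r(\eta)\le\psi^2\le\ell^{-60}$. By \eqref{rr}, $\eta\ge1/d$.

We begin with a change of scale. Let $\theta=\eta+S\Im m$, so that $\theta_a\asymp1$. Replace $G$, $M$, $X$, $S$ by
\[
\hat\theta^{1/2}G\hat\theta^{1/2},\qquad \hat\theta^{1/2}M\hat\theta^{1/2},\qquad \hat\theta^{-1/2}X\hat\theta^{-1/2},\qquad \hat\theta^{-1}S\hat\theta^{-1}.
\]
In this section the old letters, and $m=\diag M$, denote the new objects, while $\cE$, $\Pi$, $s_*$ and $r$ are unchanged. Every entry has been multiplied by a factor of order one. We now have
\[
M=(A_0-i)^{-1},\qquad G=(A_0-i+\widehat{Sm}+X)^{-1},
\]
with $A_0$ real symmetric and $\|A_0\|\le C$. Put $\mu=\Im m$, $\sigma=S\mu$ and $K_0=(|M_{ab}|^2)$. Since $M^T=M$ and $\Im M=MM^*=(1+A_0^2)^{-1}$,
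\begin{equation}\label{basic}
K_0=K_0^T,\qquad K_0\one=\mu,\qquad c\le\mu_a\le1,\qquad (K_0)_{aa}\ge c,\qquad \sigma=1-\eta/\theta .
\end{equation}
For a positive vector $\nu$ we write $\|v\|_\nu^2=\sum_a\nu_a|v_a|^2$.

\begin{proposition}\label{stab}
Let $\cB=S(M\circ M)$, where $\circ$ is the entrywise product. Then $\|(1-t\cB)^{-1}\|_\infty\le C\ell$ for $0\le t\le1$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{stab}]
By \eqref{basic}, $\|\cB\|_\infty\le1-c\eta$. We may therefore assume that $\eta$ is below a small constant. For $v\in\mathbb C^d$ put $y=\hat\mu^{-1}(M\circ M)v$ and $v'=\cB v=S\hat\mu y$. Expanding the squares gives
\begin{equation}\label{defect}
\|M\hat v-\hat yM^*\|_\HS^2=\|v\|_\mu^2-\|y\|_\mu^2,\qquad \sum_{a,b}\mu_aS_{ab}\mu_b|v'_a-y_b|^2\le\|y\|_\mu^2-\|v'\|_\mu^2 .
\end{equation}
In particular $\cB$ is a contraction for $\|\cdot\|_\mu$.

Suppose $\|v\|_\mu=1$ and $\|v-v'\|_\mu=\delta^2$ with $\delta\le1$. Write $\approx$ for equality up to $O(\delta)$ in the Euclidean norm. By \eqref{defect},
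\begin{equation}\label{near}
\|M\hat v-\hat yM^*\|_\HS=O(\delta),\qquad \sum_{a,b}S_{ab}|v_a-y_b|^2=O(\delta^2).
\end{equation}
The diagonal of the first matrix gives $mv\approx\bar my$. Multiply that matrix by $A_0-i$ on the left and by $A_0+i$ on the right, and take the diagonal again. This gives
\[
(\bar\zeta-S\bar m)v\approx(\zeta-Sm)y,\qquad \zeta_a=(A_{aa}-z)/\theta_a .
\]
By the second estimate in \eqref{near}, $(Sm)y\approx S(mv)\approx S(\bar my)\approx(S\bar m)v$. Hence $\bar\zeta v\approx\zeta y$. Thus both sums in (d), evaluated at $v-y$, are $O((\delta+\eta)^2)$, and so $\|v-y\|=O(\delta+\eta)$. Together with $mv\approx\bar my$ this gives $\|\mu v\|=O(\delta+\eta)$. Therefore $\delta\ge c$.

By the parallelogram law, $(1+\cB)/2$ has norm at most $1-c$ for $\|\cdot\|_\mu$. By convexity so does $T=(1+t\cB)/2$. Hence $\|T^j\|_\infty\le\min(1,C\sqrt d(1-c)^j)$. Summing $(1-t\cB)^{-1}=\frac12\sum_{j\ge0}T^j$ completes the proof.
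\end{proof}

Next we introduce the deterministic quantities that accompany the flow. For $0\le t\le1$ let
\[
w=w_t=1-t\sigma,\qquad \eta_t=1-t+\eta,\qquad K=K_t=K_0(1-tSK_0)^{-1}.
\]
Then $w_a\asymp\eta_t$ and $\int_0^1\dd t/\eta_t\le C\ell$. The matrix $K$ is symmetric, $\dot K=KSK$, and $Kw=\mu$ because $(1-tSK_0)\one=w$. Define also
\[
\cN=\hat\sigma-SK_0,\qquad \Phi_t=\hat w^{-1}(1-tSK_0)=1+t\hat w^{-1}\cN,\qquad Q_t(h)=\cE_\eta(h)+\frac{\|\cN h\|^2}{\eta_t}.
\]
The form $Q_t$ is positive definite and increases with $t$. We identify it with its matrix.

\begin{lemma}\label{energy}
For $h\in\mathbb R^d$ and $g=\Phi_th$ the following hold.
\begin{description}
\item[(a)] $Q_t(h)\le C\eta_t\|g\|^2$.
\item[(b)] $\eta_t\cE(g)+\eta_t\|g-\Pi h\|^2\le CQ_t(h)$ and $\|\Pi h\|_\infty^2\le\psi^2Q_t(h)$.
\item[(c)] $\langle g,\cD^0g\rangle\le CQ_t(h)$, where $\cD^0=\hat w\hat\mu-\hat wK\hat w$.
\item[(d)] $\|KS\|_{\max}\le C\psi^2$, and every column of $\hat\mu^{-1}KS$ has oscillation at most $C(\sqrt r\,\psi+\eta\psi^2)$.
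\end{description}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{energy}]
Let $h^\circ=\hat\mu^{-1}K_0h$. Each entry of $h^\circ$ is an average of entries of $h$. Expanding the squares, we find
\begin{equation}\label{squares}
2\langle\mu h,(1-tSK_0)h\rangle=\|h\|_{\mu w}^2+\|h^\circ\|_{\mu w}^2+t\sum_{a,b}\mu_aS_{ab}\mu_b(h_a-h_b^\circ)^2+\sum_{a,b}(K_0)_{ab}(h_a^\circ-h_b)^2 .
\end{equation}
The last sum is at least $c\|h-h^\circ\|^2$, by its diagonal terms. It can only increase if $h_a^\circ$ is replaced by $h_a$. It is therefore comparable to
\[
\sum_{a,b}(K_0)_{ab}(h_a-h_b)^2=\|M[\hat h,A_0]M\|_\HS^2\asymp\sum_{a,b}A_{ab}^2(h_a-h_b)^2 .
\]
Using this, Jensen's inequality and $(\cN h)_a=\sum_bS_{ab}\mu_b(h_a-h_b^\circ)$, we obtain
\begin{equation}\label{jensen}
\|h-h^\circ\|^2+\|h-\Pi h\|^2+\|\cN h\|^2\le C\cE(h)\le C\|h\|^2 .
\end{equation}
Treating $t\le1/2$ and $t\ge1/2$ separately, we deduce from \eqref{squares} that
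\begin{equation}\label{coer}
\langle\mu h,(1-tSK_0)h\rangle\asymp\eta_t\|h\|^2+\cE(h).
\end{equation}

Proof of (a). The left side of \eqref{coer} equals $\langle\mu h,wg\rangle\le C\eta_t\|h\|\|g\|$. So $\|h\|\le C\|g\|$ and $\cE_\eta(h)\le C\eta_t\|g\|^2$. For the last term of $Q_t$, use $t\cN h=w(g-h)$ if $t\ge1/2$, and \eqref{jensen} otherwise.

Part (b) follows from $g=h+t\hat w^{-1}\cN h$, \eqref{jensen} and \eqref{res}.

Proof of (c). Since $K\hat wg=\mu h^\circ$,
\[
\langle g,\cD^0g\rangle=t\langle\mu h,\cN h\rangle+\langle\mu wh,h-h^\circ\rangle+t^2\|\cN h\|_{\mu/w}^2+t\langle\mu\,\cN h,h-h^\circ\rangle .
\]
The first term is at most $C\cE_\eta(h)$, by \eqref{coer} at $t=1$ and $\cN=1-SK_0-\hat w_1$. In the second term write $w=1-t+O(\eta)$, and use \eqref{jensen} and $\langle\mu h,h-h^\circ\rangle=\frac12\sum(K_0)_{ab}(h_a-h_b)^2$. The last two terms are at most $CQ_t(h)$ by \eqref{jensen}.

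Proof of (d). Take $h=(1-tSK_0)^{-1}Se_b$, so that $h^\circ$ is the $b$th column of $\hat\mu^{-1}KS$. The columns of $S$ have Euclidean norm at most $C\sqrt{s_*}$. Splitting $h=\Pi h+(h-\Pi h)$ and using \eqref{coer}, we get
\[
c\,\cE_\eta(h)\le\langle\mu h,Se_b\rangle\le C\psi\,\cE_\eta(h)^{1/2}.
\]
Thus $\cE_\eta(h)\le C\psi^2$. Consequently $\|\Pi h\|_\infty\le C\psi^2$, $\osc\Pi h\le C\sqrt r\,\psi$ and $\|h^\circ-\Pi h\|\le C\psi$. Entrywise,
\[
h=Se_b+tS\hat\mu h^\circ=tS\hat\mu\Pi h+O(\sqrt{s_*}\,\psi).
\]
The matrix $S\hat\mu$ has nonnegative entries and row sums $1+O(\eta)$. Both claimed bounds follow for $h$, and hence for $h^\circ$.
\end{proof}

We now turn to the random matrix. Let $X_t$ be the Hermitian Brownian motion with $X_0=0$ and variance profile $tS$. Put
\[
G=G_t=(A_0-i+t\widehat{Sm}+X_t)^{-1},\qquad P=(|G_{ab}|^2),\qquad p=\Im\diag G,\qquad \varepsilon=S(\diag G-m).
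\]
Then $G_0=M$, and $G_1$ has the law of the rescaled resolvent. The imaginary part of $G^{-1}$ is $-\hat w$, so
\begin{equation}\label{ward}
\Im G=G\hat wG^*=G^*\hat wG,\qquad Pw=P^Tw=p .
\end{equation}
It\^o's formula gives
\begin{equation}\label{ito}
\dd G=-G\,\dd X\,G+G\hat\varepsilon G\,\dd t,\qquad \dd P_{ab}=2\Re(\bar G_{ab}\,\dd G_{ab})+(PSP)_{ab}\,\dd t .
\end{equation}
By \eqref{ward}, the matrix $U=1+2i\hat w^{1/2}G\hat w^{1/2}$ is unitary. The conductance matrix
\[
\cD=\tfrac14\big(1-(|U_{ab}|^2)\big)=\hat w\hat p-\hat wP\hat w
\]
has zero row sums and zero column sums. Let
\[
\Lambda=\ell^5\psi,\qquad \Delta=\cD-\cD^0,\qquad \Omega_t=\big\|Q_t^{-1/2}\Phi_t^T\Delta\Phi_tQ_t^{-1/2}\big\| .
\]
Note that $\Omega_0=0$. Let $\tau$ be the first time at which $\|G-M\|_{\max}=\Lambda$ or $\Omega_t=\ell^2\Lambda$, with $\tau=1$ if there is no such time. For $t\le\tau$,
\begin{equation}\label{apriori}
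P_{ab}\le2(K_0)_{ab}+2\Lambda^2,\qquad \|SP\|_{\max}+\|PS\|_{\max}\le C\Lambda^2,\qquad \|P\|_\infty+\|P^T\|_\infty\le C/\eta_t .
\end{equation}

\begin{lemma}\label{fa}
W.o.p., $\|\varepsilon\|_\infty\le C\ell^2\Lambda^{3/2}$ for all $t\le\tau$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{fa}]
Fix $t$ and an index $x$. Since $G-M=-M(X_t+t\widehat{Sm})G$,
\begin{equation}\label{Theta}
\Theta_x:=\sum_aS_{xa}\big(M(X_t+t\widehat{Sm}+t\hat\varepsilon)G\big)_{aa}=-\varepsilon_x+t\sum_aS_{xa}(M\hat\varepsilon G)_{aa}.
\end{equation}
Gaussian integration by parts gives $\E[\Theta_xF]=\E\,\partial_YF$ for locally Lipschitz functions $F$ of $X_t$ which, with their derivatives, grow at most polynomially. Here
\[
\partial_Y=\sum_{b,c}Y_{cb}\frac{\partial}{\partial X_{cb}},\qquad Y_{cb}=tS_{cb}\sum_aG_{ca}S_{xa}M_{ab}.
\]
Suppose $\|G-M\|_{\max}\le3\Lambda$. Summing first over $c$ by the Cauchy--Schwarz inequality, and then using (c), we get
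\[
|(GYG)_{ij}|+|(G^*YG^*)_{ij}|\le C\Lambda^2\sum_{a,b}S_{xa}|M_{ab}|\,(|M_{bj}|+3\Lambda)\le C\Lambda^3 .
\]
Write $Y=Y_1+iY_2$ with $Y_1,Y_2$ Hermitian. The last bound shows that $\|\partial_{Y_j}G\|_{\max}\le C\Lambda^3$. By (c) and the right side of \eqref{Theta}, $|\Theta_x|\le C\Lambda$ and $|\partial_{Y_j}\Theta_x|\le C\Lambda^3$.

Let $\chi=\min\{1,(3-\|G-M\|_{\max}/\Lambda)_+\}$ and $F=\chi\Re\Theta_x$. Then $|\partial_{Y_1}F|\le C\Lambda^3$ almost everywhere, and so
\[
\E F^{2j}\le\E[F^{2j-1}\Re\Theta_x]\le Cj\Lambda^3\,\E F^{2j-2}\qquad(j\ge1).
\]
Hence $|F|\le\ell\Lambda^{3/2}$ w.o.p., and the same holds for $\chi\Im\Theta_x$. Take a union bound over $x$ and over a time grid of mesh $d^{-30}$. The modulus of continuity of $X_t$ and the bound $\|G\|\le Cd$ then give $\|\Theta\|_\infty\le C\ell\Lambda^{3/2}$ for all $t\le\tau$, w.o.p. Finally, \eqref{Theta} reads $(1-t\cB)\varepsilon=-\Theta+O(\Lambda^2)$ entrywise, and Proposition \ref{stab} applies.
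\end{proof}

The next proposition is the central step.

\begin{proposition}\label{cond}
W.o.p., $\Omega_t\le C\ell^{3/2}\Lambda$ for all $t\le\tau$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{cond}]
Throughout, $t\le\tau$, $f=\Phi_th$ and $g=\Phi_th'$. Suppose first that $Q_t(h)\le1$ and $Q_t(h')\le1$. Lemma \ref{energy} and the definition of $\tau$ give
\begin{equation}\label{fbounds}
\|[\hat f,U]\|_\HS^2=8\langle f,\cD f\rangle\le C,\qquad \cE(f)\le\frac C{\eta_t},\qquad \|\Delta f\|+\|\Delta^Tf\|\le C\ell^2\Lambda\sqrt{\eta_t}.
\end{equation}
The Cauchy--Schwarz inequality applied to $(\cD f)_a=\sum_bw_aP_{ab}w_b(f_a-f_b)$ gives in addition
\begin{equation}\label{Df}
\|\cD f\|+\|\cD^Tf\|\le C\sqrt{\eta_t}.
\end{equation}
The same bounds hold for $g$.

We use unitarity through the following identity. If $U$ varies by $\delta U=iJU$ with $J$ Hermitian, then
\begin{equation}\label{vary}
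\langle f,\delta\cD\,g\rangle=-\frac i4\tr\big([\hat f,J]\,U\hat gU^*\big)=-\frac i4\tr\big([\hat f,J]\,[U,\hat g]\,U^*\big).
\end{equation}
The second equality holds because $\tr([\hat f,J]\hat g)=0$.

\emph{The drift.} Let $\delta_\varepsilon$ denote the derivative at $s=0$ when $G^{-1}$ is replaced by $G^{-1}-s\hat\varepsilon$. Thus $\delta_\varepsilon G=G\hat\varepsilon G$ and $\delta_\varepsilon w=\Im\varepsilon$, and $U$ stays unitary. With $\alpha=\varepsilon/w$,
\[
\delta_\varepsilon U=\tfrac12(\Im\hat\alpha)(U-1)+\tfrac12(U-1)\Im\hat\alpha+\tfrac1{2i}(U-1)\hat\alpha(U-1).
\]
Diagonal matrices commute with $\hat f$. Hence $J=-i(\delta_\varepsilon U)U^*$ satisfies $\|[\hat f,J]\|_\HS\le C\|\alpha\|_\infty\|[\hat f,U]\|_\HS$. Since $\|\varepsilon\|_\infty\le C\Lambda$, \eqref{vary} and \eqref{fbounds} yield
\begin{equation}\label{d1}
|\langle f,\delta_\varepsilon\cD\,g\rangle|\le C\Lambda/\eta_t .
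\end{equation}

We have $\dot w=\Im\varepsilon-Sp$. By \eqref{ito}, the drift of $\hat wP\hat w$ is therefore
\[
\delta_\varepsilon(\hat wP\hat w)+\hat wPSP\hat w-\widehat{Sp}\,P\hat w-\hat wP\,\widehat{Sp}.
\]
Substitute $\hat wP=\hat p-\cD\hat w^{-1}$ and $P\hat w=\hat p-\hat w^{-1}\cD$, and put $N_p=\widehat{Sp}-S\hat p$. We find that the drift of $\cD$ is $\delta_\varepsilon\cD+\cR_p(\cD)$, where
\[
\cR_p(\cD)=\hat pN_p-\cD\hat w^{-1}N_p-N_p^T\hat w^{-1}\cD-\cD\hat w^{-1}S\hat w^{-1}\cD .
\]
Indeed, the two sides agree off the diagonal, and both have zero row sums. The same computation gives $\dot\cD^0=\cR_\mu(\cD^0)$.

Note that $(N_pg)_a=\sum_bS_{ab}p_b(g_a-g_b)$, and that $\hat pN_p$ is the Laplacian with symmetric weights $p_aS_{ab}p_b$. As $\|p-\mu\|_\infty\le\Lambda$,
\[
\|(N_p-N_\mu)g\|\le C\Lambda\sqrt{\cE(g)},\qquad |\langle f,(\hat pN_p-\hat\mu N_\mu)g\rangle|\le C\Lambda\sqrt{\cE(f)\cE(g)} .
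\]
With \eqref{fbounds} and \eqref{Df} this shows
\begin{equation}\label{d2}
|\langle f,(\cR_p(\cD)-\cR_\mu(\cD))g\rangle|\le C\Lambda/\eta_t .
\end{equation}
Next,
\[
\cR_\mu(\cD)-\cR_\mu(\cD^0)=-\Delta\mathcal A-\mathcal A^T\Delta-\Delta\hat w^{-1}S\hat w^{-1}\Delta,\qquad \mathcal A=\hat w^{-1}(\hat\sigma-SK\hat w).
\]
Direct differentiation gives $\dot\Phi_t=\mathcal A\Phi_t$. So the two linear terms cancel in the evolution of $\Phi_t^T\Delta\Phi_t$. By \eqref{fbounds}, the quadratic term contributes at most $C\ell^4\Lambda^2/\eta_t\le C\Lambda/\eta_t$. Combining this with \eqref{d1} and \eqref{d2}, the drift of $\langle h,\Phi_t^T\Delta\Phi_th'\rangle$ is bounded by $C\Lambda/\eta_t$ in absolute value. Since $Q_t$ increases, the integrated drift contributes at most $C\ell\Lambda$ to $\Omega_t$.

\emph{The martingale.} Let $V=\hat w^{1/2}G$. By \eqref{ward}, $V^*U=G\hat w^{1/2}$. Hence the variation $-G\,\dd X\,G$ of $G$ corresponds to $J=-2V\,\dd X\,V^*$ in \eqref{vary}. Expand $[\hat f,J]$ by the Leibniz rule. Up to constant factors, the martingale part of $\langle f,\dd\cD\,g\rangle$ is the sum of
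\[
\tr\big(\dd X\,G\hat w^{1/2}\hat gF\big),\quad\text{its complex conjugate,}\quad\text{and}\quad\tr\big([\hat f,\dd X]\,G\hat w\hat gG^*\big).
\]
Here $F=U^*[\hat f,V]$, and $\|F\|_\HS^2\le C/\eta_t$ by \eqref{fbounds}. The rate of the quadratic variation is thus at most $C(I_1+I_2)$, where
\[
I_1=\sum_{a,b}S_{ab}\Big|\sum_cG_{ac}w_c^{1/2}F_{cb}\,g_c\Big|^2,\qquad I_2=\sum_{a,b}S_{ab}(f_a-f_b)^2\Big|\sum_cG_{ac}w_c\bar G_{bc}\,g_c\Big|^2 .
\]

Fix a nonrandom $t_*\ge t$ and let $Q_{t_*}(h)\le1$. We sum these rates as $h'$ runs over a $Q_{t_*}$-orthonormal basis. Split $g=\Pi h'+(g-\Pi h')$. By Lemma \ref{energy}(b) and duality, for every $y\in\mathbb C^d$,
\begin{equation}\label{gff}
\sum_{h'}\Big|\sum_cy_cg_c\Big|^2\le C\psi^2\|y\|_1^2+C\eta_t^{-1}\|y\|^2 .
\end{equation}
For $I_1$ we have $\|y\|_1^2\le p_a\|Fe_b\|^2$ and $\eta_t^{-1}\|y\|^2\le C\sum_cP_{ac}|F_{cb}|^2$. Therefore
\[
\sum_{h'}I_1\le C(\psi^2+\|SP\|_{\max})\|F\|_\HS^2\le C\Lambda^2/\eta_t .
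\]
For $I_2$ we have $\|y\|_1\le C$ and, by \eqref{apriori}, $\eta_t^{-1}\|y\|^2\le C\eta_t(PP^T)_{ab}\le C\Lambda^2+C(K_0^2)_{ab}$. Therefore
\[
\sum_{h'}I_2\le C\Lambda^2\cE(f)+Cs_*\sum_{a,b}(K_0^2)_{ab}(f_a-f_b)^2\le C\Lambda^2\cE(f)\le C\Lambda^2/\eta_t .
\]

Transposing $X_t$ transposes $G$ and $\cD$, so the same bounds hold with the roles of $h$ and $h'$ exchanged. Consequently the martingale part of $Q_{t_*}^{-1/2}\Phi_t^T\Delta\Phi_tQ_{t_*}^{-1/2}$, stopped at $\tau\wedge t_*$, satisfies the hypothesis of Lemma \ref{mart} with $v(t)=C\Lambda^2/\eta_t$. Its norm stays below $C\ell^{3/2}\Lambda$ w.o.p.

Apply this at the $O(\ell)$ times $t_*$ with $\eta_{t_*}=2^j\eta$. Every $t$ has such a $t_*\ge t$ with $Q_{t_*}\le2Q_t$. The proposition follows.
\end{proof}

By Lemma \ref{energy}(a), $\|\Delta\|\le C\ell^2\Lambda\eta_t$ for $t\le\tau$. Since $\hat w(P-K)\hat w=\hat w(\hat p-\hat\mu)-\Delta$, it follows that
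\begin{equation}\label{PK}
\|P-K\|\le C\ell^2\Lambda/\eta_t\qquad(t\le\tau).
\end{equation}
The next lemma turns this operator bound into pointwise information. Put $\vartheta=\ell^2\Lambda^{5/2}$, and note that $\psi^3\le\vartheta\le\psi^2$.

\begin{lemma}\label{spread}
Let $f\in\mathbb R^d$ be nonrandom with $\|f\|_1\le C$ and $\|f\|_\infty\le C\psi^2$. Let $\Gamma$ be a nonrandom real symmetric matrix with $\|\Gamma\|\le C$, and put $v_t=P_tf$. Then $\|v_t\|_1\le C/\eta_t$ for $t\le\tau$. Moreover, w.o.p.\ for all $t\le\tau$,
\begin{align}
\langle v_t,\Gamma v_t\rangle&\le C\|f\|_\infty+2\int_0^t\langle\Gamma v_s,K_sSv_s\rangle\,\dd s+C\vartheta/\eta_t,\label{two}\\
\|v_t\|_\infty&\le C\|f\|_\infty+C\Lambda\int_0^t\frac{\|v_s\|}{\sqrt{\eta_s}}\,\dd s+C\ell\vartheta.\label{infty}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{spread}]
Let $v^+=P|f|$. By \eqref{apriori}, $\|v^+\|_\infty\le C\Lambda^2$ and $\|v^+\|_1\le C/\eta_t$, so $\|v\|^2\le C\Lambda^2/\eta_t$. By \eqref{ito},
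\[
\dd v=PSv\,\dd t+\beta\,\dd t+\dd Z,\qquad \beta_a=2\Re\sum_bf_b\bar G_{ab}(G\hat\varepsilon G)_{ab},
\]
where $Z$ is a martingale. From \eqref{ward} we get $\|G\hat\varepsilon G\|_{\max}\le C\|\varepsilon\|_\infty/\eta_t$, and hence
\[
|\beta_a|\le C\|\varepsilon\|_\infty\sqrt{v_a^+}/\eta_t .
\]
Fix $a$ and put $\xi_b=f_b\bar G_{ab}$, so that $\dd Z_a=-2\Re(G\,\dd X\,G\xi)_a$. The rate of its quadratic variation is at most
\[
4\|PS\|_{\max}\|G\xi\|^2\le\frac{C\Lambda^2}{\eta_t}\,\xi^*(\Im G)\xi\le\frac{C\Lambda^2}{\eta_t}\big(\|\xi\|^2+\Lambda\|\xi\|_1^2\big)\le\frac{C\Lambda^3v_a^+}{\eta_t}.
\]
The rows of $PS$ have Euclidean norm at most $C\Lambda/\sqrt{\eta_t}$. So \eqref{infty} follows from Lemma \ref{fa} and the scalar case of Lemma \ref{mart}.

For \eqref{two}, apply It\^o's formula to $\langle v,\Gamma v\rangle$. Replacing $P$ by $K$ in the drift costs $C\ell^2\Lambda^3/\eta_t^2$, by \eqref{PK}. The term with $\beta$ costs $C\|v\|\|\beta\|\le C\vartheta/\eta_t^2$. The It\^o correction is at most $C\Lambda^3/\eta_t^2$. The martingale part has quadratic variation rate at most $C\Lambda^5/\eta_t^3$. By Lemma \ref{mart} at the dyadic times used above, it is bounded by $C\ell\Lambda^{5/2}/\eta_t$ w.o.p. Integration gives \eqref{two}.
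\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
Apply Lemma \ref{spread} with $\Gamma=I$ and with $f$ equal to each column of $S$. By Lemma \ref{energy}(d), $\langle v,KSv\rangle\le C\psi^2/\eta_t^2$. So \eqref{two} gives $\|v_t\|^2\le C\psi^2/\eta_t$, and then \eqref{infty} gives $\|PS\|_{\max}\le C\ell\Lambda\psi$. By \eqref{apriori}, w.o.p.
\[
\|PSP\|_{\max}\le C\ell\Lambda\psi/\eta_t\qquad(t\le\tau).
\]
The entry $(PSP)_{ab}$ is the quadratic variation rate of $G_{ab}$. Stop the martingale in \eqref{ito} if this bound fails, and use Lemmas \ref{mart} and \ref{fa}. We obtain, w.o.p.\ for all $t\le\tau$,
\[
\|G_t-M\|_{\max}\le C\ell^2\sqrt{\Lambda\psi}+C\ell^3\Lambda^{3/2}=o(\Lambda).
\]
By Proposition \ref{cond}, also $\Omega_t=o(\ell^2\Lambda)$. Neither threshold is reached, so $\tau=1$ w.o.p. Taking $\psi^2=r(\eta)$ proves (i).

For (ii), take $\eta=\ell^{61}/d$. By \eqref{rr}, part (i) applies at every point $E$ of a $d^{-1}$-net of the set of regular energies. If $|\lambda_i-E|\le\eta$, then $|u_i(a)|^2\le2\eta\,\Im G_{aa}(E+i\eta)\le C\eta$.
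\end{proof}

\section{The spacings of the eigenvalues}\label{sec3}

We return to the original normalization. The comparison below perturbs the profile slightly, so we first check that the hypotheses survive.

\begin{lemma}\label{pert}
Let $E$ be regular and $z=E+i\eta$ with $0<\eta\le1$. Let $S'$ be a symmetric matrix with $S'\ge S/2$ entrywise and $\|S'\|_{\max}\le Cs_*$. Let $z'\in\mathbb C^+$, and suppose $\delta=\|S'-S\|_\infty+|z'-z|\le d^{-1/2}$. Then the solution $M'$ of \eqref{dyson} for $S'$ satisfies $\|M'(z')-M(z)\|_\infty\le C\ell\delta$. In particular (a)--(d) hold for $S'$ and $z'$ with a larger constant. The resistance of $(A,S')$ is at most $Cr$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{pert}]
The vector $\omega=z+Sm$ solves $\omega=z+S\diag(A-\hat\omega)^{-1}$. The linearization of this equation is $1-S(M\circ M)=\hat\theta(1-\cB)\hat\theta^{-1}$. Its inverse is bounded by $C\ell$ in the supremum norm, since the proof of Proposition \ref{stab} makes no use of $\psi$. By (c), the remainder is quadratic in that norm. The contraction principle gives a solution $\omega'$ of the perturbed equation with $\|\omega'-\omega\|_\infty\le C\ell\delta$. As $\Im\omega'>0$, uniqueness shows that $M'(z')=(A-\hat\omega')^{-1}$, and the first claim follows.

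The new energy is at least $\cE/2$. The normalized rows of $S'$ form a stochastic matrix $\Pi'$ with entries at most $Cs_*$. By \eqref{jensen}, $\osc\Pi'h\le\osc\Pi h+C\sqrt{s_*\cE(h)}$. This proves the last claim.
\end{proof}

We next show that the eigenvectors in a short window are equidistributed according to $\Im m(E)$.

\begin{theorem}\label{qe}
Let $E$ be regular, $\ell^{121}\le q\le d^{1/4}$ and $r\le C/q$. Let $f\in\mathbb R^d$ be nonrandom with $\|f\|_1\le C$, $\|f\|_\infty\le C/q$ and $|\langle f,\Im m(E)\rangle|\le d^{-1/4}$. Then w.o.p.
\[
\frac1q\sum_{i:\,|\lambda_i-E|\le q/d}\ \sum_{j:\,|\lambda_j-\lambda_i|\le\sqrt q/d}\big|d\,u_i^*\hat fu_j\big|^2\le C\ell^{14}q^{-1/16}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{qe}]
Let $\eta=\sqrt q/d$ and $z=x+i\eta$ with $|x-E|\le2q/d$. By Lemma \ref{pert} and \eqref{rr}, Section \ref{sec2} applies at $z$ with $\psi^2=Cq^{-1/2}$. We claim that w.o.p.
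\begin{equation}\label{traceless}
|\tr(\hat fG\hat fG^*)|\le C\ell^{14}q^{-9/16}.
\end{equation}

Pass to the variables of Section \ref{sec2}, replacing $f$ by $f/\theta$. The trace becomes $\langle f,v_1\rangle$, where $v_t=P_tf$, and we have $|\langle f,\mu\rangle|\le\Lambda$. Apply Lemma \ref{spread} with $\Gamma=\hat\mu^{-1}-\one\one^T/\langle\one,\mu\rangle$. For this choice,
\[
\langle v,\Gamma v\rangle=\|v-\gamma\mu\|_{1/\mu}^2\quad\text{with }\gamma=\frac{\langle\one,v\rangle}{\langle\one,\mu\rangle},\qquad \langle\Gamma v,\mu\rangle=0,\qquad \|\Gamma v\|_1\le C\|v\|_1 .
\]
Because $\langle\Gamma v,\mu\rangle=0$, only the oscillation in Lemma \ref{energy}(d) contributes to $\langle\Gamma v,KSv\rangle$. That oscillation is $O(\psi^3)$, so $|\langle\Gamma v,KSv\rangle|\le C\psi^3/\eta_t^2$. Now \eqref{two} gives $\|v-\gamma\mu\|^2\le C\vartheta/\eta_t$.

By \eqref{ward}, $\langle w,v\rangle=\langle p,f\rangle=O(\Lambda)$. Hence
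\[
d\gamma^2\le C\|v-\gamma\mu\|^2+\frac{C\Lambda^2}{d\eta_t^2}\le\frac{C\vartheta}{\eta_t},
\]
and so $\|v_t\|^2\le C\vartheta/\eta_t$. By \eqref{infty}, $\|v_1\|_\infty\le C\ell\Lambda\sqrt\vartheta\le C\ell^{14}\psi^{9/4}$. This proves \eqref{traceless}. By a union bound over a fine grid, it holds for all $x$ at once.

The function $\Xi(z)=\tr(\hat fG(z)\hat fG(z))$ is analytic in $\mathbb C^+$. By Theorem \ref{main}(i), w.o.p.\ $|\Xi(x+iy)|\le C\ell^{10}/(dy)$ on the rectangle $|x-E|\le2q/d$, $\eta\le y\le q/d$. By Cauchy's theorem, its integral along the bottom side is $O(\ell^{11}/d)$. Moreover
\[
2\tr(\hat f\,\Im G\,\hat f\,\Im G)=\tr(\hat fG\hat fG^*)-\Re\Xi .
\]
Integrating along the bottom side and using \eqref{traceless}, we obtain
\[
\sum_{i,j}|u_i^*\hat fu_j|^2\int_{|x-E|\le2q/d}\frac{\eta^2\,\dd x}{|\lambda_i-z|^2|\lambda_j-z|^2}\le\frac{C\ell^{14}q^{7/16}}d .
\]
For each pair $(i,j)$ in the theorem the integral is at least $c/\eta$. The assertion follows.
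\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $k=\ell^{61}$, $\nu=\Im m(E)$ and
\[
\Sigma=\frac{(S\nu)(S\nu)^T}{\langle\nu,S\nu\rangle}-S .
\]
Then $\Sigma\nu=0$, and the entries of the first matrix are of order $1/d$. Let $H^t$ have signal $A$ and profile $S+t\Sigma$, for $0\le t\le t_0=C_1k^2/d$. Choose the constant $C_1$ so large that, entrywise,
\[
S'=S+t_0\Sigma-k^2d^{-2}\one\one^T\ge(1-t_0)S .
\]
Lemma \ref{pert} applies to all these profiles, because $s_*\ge c/d$.

In distribution, $H^{t_0}=H'+(k/d)\mathcal G$. Here $H'$ has profile $S'$, and $\mathcal G$ is an independent GUE matrix with entries of variance one. By Theorem \ref{main}(i) and Lemma \ref{pert}, the matrix $d(H'-E')$ satisfies w.o.p.\ the hypotheses of Lemma \ref{window}, given in the appendix, with $m_*=d^{-1}\sum_am_a(E)$. So the conclusion holds for $H^{t_0}$.

It remains to compare the Laplace functionals of $H^{t_0}$ and $H^0=H$. Fix a smooth compactly supported $\phi\ge0$. Put $\varphi(x)=\phi(d\rho(E)(x-E'))$ and $F(H)=e^{-\tr\varphi(H)}$. Let $\lambda_i,u_i$ now refer to $H^t$. Gaussian interpolation gives
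\begin{equation}\label{interp}
\frac{\dd}{\dd t}\E F(H^t)=\frac12\,\E\Big[F(H^t)\sum_{a,b}\Sigma_{ab}\Big(|\varphi'(H^t)_{ab}|^2-\sum_{i,j}\frac{\varphi'(\lambda_i)-\varphi'(\lambda_j)}{\lambda_i-\lambda_j}|u_j(a)|^2|u_i(b)|^2\Big)\Big],
\end{equation}
where the quotient is read as $\varphi''(\lambda_i)$ when $\lambda_i=\lambda_j$.

By Theorem \ref{main}(i), w.o.p.\ $\sum_{|\lambda_j-x|\le y}|u_j(a)|^2\le Cy$ for all $a$, all $|x-E|\le2q/d$ and all $y\ge k/d$. For such $x$ this implies
\begin{equation}\label{logsum}
\sum_j\frac{|u_j(a)|^2}{|\lambda_j-x|+1/d}\le Ck .
\end{equation}
Put $T_{ij}^a=d\sum_b\Sigma_{ab}\bar u_i(b)u_j(b)$, and let $\mathcal I$ be the set of $i$ with $\lambda_i$ in the support of $\varphi$. We have $|\varphi'|\le Cd$, and $|u_i(a)|^2\le Ck/d$ for $i\in\mathcal I$. So the first part of the sum in \eqref{interp} is at most $Ck\sum_a\sum_{i,j\in\mathcal I}|T_{ij}^a|$ in absolute value.

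The difference quotient is bounded by $Cd/(|\lambda_i-\lambda_j|+1/d)$, and it vanishes unless $i$ or $j$ lies in $\mathcal I$. By symmetry and \eqref{logsum}, the second part is at most $Ck\sum_a\sum_{i\in\mathcal I}|T_{ii}^a|$ in absolute value.

Now average over $E'$. A given $i$ lies in $\mathcal I$ with probability at most $C/q$. Only pairs with $|\lambda_i-E|\le q/d$ and $|\lambda_i-\lambda_j|\le C/d$ can occur, and there are at most $Cqk$ of them. Theorem \ref{qe} applies to $H^t$ with $f$ equal to any column of $\Sigma$. By the Cauchy--Schwarz inequality,
\[
\Big|\frac{\dd}{\dd t}\E F(H^t)\Big|\le Ck\,d\,\big(k\,\ell^{14}q^{-1/16}\big)^{1/2}+d^Ce^{-c\ell^2}.
\]
Integrating up to $t_0$ gives $O(k^{7/2}\ell^7q^{-1/32})=o(1)$. This proves the first assertion.

The relative entropy of the law of $H-sI$ with respect to that of $H$ is $\frac12s^2\sum_a1/S_{aa}$. Under the additional hypothesis it tends to zero uniformly for $|s|\le q/d$. Pinsker's inequality then gives the second assertion.
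\end{proof}

\section{Appendix}

The first lemma is a standard matrix martingale inequality; compare \cite{Tr}. We include its short proof.

\begin{lemma}\label{mart}
Let $Z_t=\sum_\alpha\int_0^tY_s^\alpha\,\dd b_s^\alpha$, where the $b^\alpha$ are finitely many independent Brownian motions and the $Y^\alpha$ are predictable real $j\times j$ matrices. Suppose that $\sum_\alpha Y_s^\alpha(Y_s^\alpha)^T$ and $\sum_\alpha(Y_s^\alpha)^TY_s^\alpha$ have norm at most $v(s)$, where $v$ is nonrandom. Then for $x>0$,
\[
\mathbb P\Big(\sup_{s\le t}\|Z_s\|>x\Big(\int_0^tv\Big)^{1/2}\Big)\le2j\,e^{-x^2/2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mart}]
Replace each matrix $Y$ by $\left(\begin{smallmatrix}0&Y\\Y^T&0\end{smallmatrix}\right)$, so that all matrices are symmetric of size $2j$. The second derivative of $\tr e^{\lambda Z}$ in the direction $Y$ is at most $\lambda^2\tr(e^{\lambda Z}Y^2)$, because the logarithmic mean is at most the arithmetic mean. Hence $\exp(-\frac{\lambda^2}2\int_0^sv)\tr e^{\lambda Z_s}$ is a positive supermartingale. Apply the maximal inequality and optimize over $\lambda$.
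\end{proof}

We use the following case of Theorem 2.2 of Landon, Sosoe and Yau \cite{LSY}, in the complex Hermitian version covered by the remark after that theorem.

\begin{quote}
Let $V$ be a nonrandom $j\times j$ Hermitian matrix with $\|V\|\le j^C$, and let $m_V(z)=j^{-1}\tr(V-z)^{-1}$. Fix $\delta>0$, and let $j^{\delta-1}\le y_0\le j^{-\delta}$ and $x_0\le j^{-\delta}$. Suppose $c\le\Im m_V(x+iy)\le C$ for $|x|\le x_0$ and $y_0\le y\le10$. Let $y_0j^\delta\le t\le j^{-\delta}x_0^2$, and let $\mathcal W$ be a GUE matrix with entries of variance $1/j$. Let $\rho_t$ be the density of the free convolution of the spectral distribution of $V$ with the semicircle law of variance $t$. Then, as $j\to\infty$, the correlation functions of the eigenvalues of $j\rho_t(0)(V+\sqrt t\,\mathcal W)$ converge vaguely to those of the sine process.
\end{quote}

The sine process is determined by its correlation functions, so convergence in distribution follows. We also recall from \cite{Bi} that $\rho_t(0)=\Im\omega/(\pi t)$ whenever $\omega\in\mathbb C^+$ solves $\omega=t\,m_V(\omega)$.

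Applied to the whole matrix, this theorem would need a Gaussian component larger than ours by a power of $d$. We therefore apply it to a block of polylogarithmic size.

\begin{lemma}\label{window}
Let $k=\ell^{61}$. Let $V$ be a nonrandom $d\times d$ Hermitian matrix, and put $g_V(z)=\tr(V-z)^{-1}$. Suppose that $\Im g_V(iy)\le C$ for all $y\ge k$. Suppose also that $g_V(z)=m_*+o(1)$ uniformly for $|z|\le k^9$ and $\Im z\ge k$, where $|m_*|\le C$ and $\Im m_*=\pi\rho\ge c$. If $\mathcal G$ is a GUE matrix with entries of variance one, then the eigenvalue process of $\rho(V+k\mathcal G)$ converges in distribution to the sine process.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{window}]
We may take $V$ diagonal, with entries $v_i$. Put $b=k^8$ and $I=\{i:|v_i|\le b\}$, and let $J$ be the complement of $I$. The first hypothesis gives $\#\{i:|v_i|\le y\}\le\min(Cy,d)$ for $y\ge k$. Therefore
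\[
|I|\le Cb,\qquad \sum_{i\in J}v_i^{-2}\le C/b,\qquad \sum_{i\in J}|v_i|^{-1}\le C\ell .
\]
Let $\mathcal G_I$, $\mathcal G_J$ and $Y$ be the $I\times I$, $J\times J$ and $J\times I$ blocks of $\mathcal G$. They are independent. Put $T=|V_J|^{-1/2}$, so that $\|T\|^2\le1/b$ and $\|T\|_\HS^2\le C\ell$. Chevet's inequality and Gaussian concentration give, w.o.p.,
\[
\|T\mathcal G_JT\|\le C\|T\|(\|T\|_\HS+\ell\|T\|)=o(1/k),\qquad \|TY\|\le C\big(\|T\|_\HS+\sqrt b\,\|T\|\big)\le C\sqrt\ell .
\]
For real $|x|\le b/2$, the matrix $R(x)=(V_J+k\mathcal G_J-x)^{-1}$ therefore exists and equals $TO_xT$ with $\|O_x\|\le C$. In particular,
\[
|\tr R(0)|\le C\ell,\qquad \|R(0)\|_\HS^2\le C\ell/b,\qquad \|Y^*(R(x)-R(0))Y\|\le C|x|\ell/b .
\]

Let $V'=V_I-k^2Y^*R(0)Y$, which is independent of $\mathcal G_I$. For bounded $x$, the Schur complement of the $J\times J$ block in $V+k\mathcal G-x$ is within $o(1)$ of $V'+k\mathcal G_I-x$ in norm. By additivity of inertia, the counting functions of $V+k\mathcal G$ and $V'+k\mathcal G_I$ agree on bounded sets, up to an additive constant and an $o(1)$ change of the argument. So it suffices to treat $V'+k\mathcal G_I$.

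Put $s=k^2\tr R(0)=O(k^2\ell)$. By the Hanson--Wright inequality, w.o.p.
\[
\|V'-(V_I-s)\|_{\max}\le Ck^2\ell^2\|R(0)\|_\HS\le1/k .
\]
Let $|z|\le b/4$ and $\Im z\ge k$. By the second hypothesis, each subinterval of $[-b,b]$ of length $k$ contains $O(k)$ of the $v_i$. Hence $\tr|V_I-s-z|^{-1}\le C\ell$. After multiplication by $|V_I-s-z|^{-1/2}$ on both sides, the perturbation $V'-(V_I-s)$ has Hilbert--Schmidt norm at most $C\ell/k$. The Neumann series then gives $g_{V'}(z)=g_{V_I}(z+s)+O(\ell^2/k)$. Since $g_{V_I}=g_V-g_{V_J}$, we arrive at
\begin{equation}\label{gv}
g_{V'}(z)=m'+o(1)+O(|z|/b),\qquad m'=m_*-g_{V_J}(0)=O(\ell),\qquad \Im m'=\pi\rho .
\end{equation}

Thus $\Im g_{V'}\asymp1$ for $|z|\le cb$ and $\Im z\ge k$. This forces $j=|I|\asymp b$. By Harnack's inequality, $\Im g_{V'}\asymp1$ also for $|\Re z|\le k^7$ and $k\le\Im z\le10j$. Moreover $\|V'\|\le Cb$. Conditionally on $V'$, the quoted theorem therefore applies to $V'/j$ with $y_0=k/j$, $x_0=k^7/j$ and $t=k^2/j$.

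Finally, by \eqref{gv} the map $\omega\mapsto k^2g_{V'}(\omega)$ sends a disc of radius $o(k^2)$ about $k^2m'$ into itself. It has a fixed point there, and so $\rho_t(0)=\rho+o(1)$. The proof is complete.
\end{proof}

\end{document}
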